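\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{Proposition}{Proposition}[subsection]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Main}{Theorem}
\theoremstyle{definition}
\newtheorem{Example}[Proposition]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\SL}{{\rm SL}}

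\begin{document}

\title{Cohomology of lattices and of quotients of Drinfeld's upper half space
in the defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected simple group of rank $r$ over a local field of
characteristic $p$, and let $V$ be an algebraic representation of $G$. We show
that below degree $r$ the cohomology $H^*(\Gamma,V)$ of a cocompact lattice, or
of a sufficiently large $S$-arithmetic group, is built from $H^*(\Gamma,\F_p)$
and from vector spaces which do not depend on $\Gamma$. For $\SL_{d+1}$ we
obtain a K\"unneth formula, whose second factor is the cohomology of
$\SL_{d+1}(\F_q(t))$. We deduce an analogue of the Garland--Casselman vanishing
theorem in the defining characteristic. It yields vanishing theorems and
dimension formulas for homogeneous vector bundles on compact quotients of
Drinfeld's upper half space.
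\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $K$ be a non-archimedean local field and let $\cX\subset\P^d_K$ be
Drinfeld's upper half space. A torsion-free cocompact lattice
$\Gamma\subset\SL_{d+1}(K)$ gives a smooth projective variety
$\cX_\Gamma=\Gamma\backslash\cX$ \cite{Mu}, and an algebraic representation $V$
gives a local system on it. Schneider \cite{S} introduced the holomorphic
discrete series $\cF(\cX)$, for homogeneous vector bundles $\cF$ on $\P^d_K$, in
order to understand the cohomology of these local systems. Orlik \cite{O}
described $\cF(\cX)$ by a filtration whose smallest step is the algebraic
representation $H^0(\P^d_K,\cF)$, and Linden \cite{Li} carried this description
over to positive characteristic. To pass from $\cX$ to $\cX_\Gamma$ one has to
know first of all the groups $H^i(\Gamma,V)$.

If $K$ has characteristic zero, these groups vanish for $0<i<d$. This rests on
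the theorem of Garland \cite{Ga} and Casselman \cite{Ca} and on arithmeticity,
cf.\ \cite[Ch.~XIII]{BW}. The argument embeds the coefficient field into
$\mathbb C$, so it says nothing about algebraic representations in
characteristic $p$. In fact the statement becomes false there: Prasad \cite{Pr}
found that $H^1$ with adjoint coefficients need not vanish. The superrigidity
theorem of Margulis and Venkataramana \cite{Ma}, \cite{V} does hold in
characteristic $p$, and it suggests that $H^i(\Gamma,V)$ should depend very
little on $\Gamma$. We prove this in all degrees below the rank.

From now on $K=\F_q((\pi))$ has characteristic $p$. Let $\bG$ be a simply
connected, absolutely almost simple $K$-group of $K$-rank $r\geq1$, and put
$G=\bG(K)$. No assumption is made on $p$ or $q$. Let $\Gamma$ be an abstract
group with a homomorphism to $G$, and let $1\le m\le r$. We say that $\Gamma$ is
\emph{of type $m$} if, for one and hence for every compact open subgroup
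$G_0\subset G$, the set $\Gamma\backslash G/G_0$ is finite and the preimage of
$G_0$ in $\Gamma$ has the finiteness property $FP_m$. Cocompact lattices are of
type $r$, and so is for instance $\bG(O_S)$ for a Chevalley group $\bG$ and
$|S|\geq3$, see Example \ref{examples}. A finite-dimensional $K[\Gamma]$-module
$W$ is called \emph{bounded} if it has an invariant norm.

In Section 1 we attach to a finite-dimensional algebraic representation $V$ of
$\bG$ certain $K[G]$-modules $\cH^j(V)$, $j\geq 0$. Our main result is the
following.

\begin{Main}\label{T1}
The group $G$ acts trivially on $\cH^j(V)$ for all $j<r$. For $\Gamma$ of type
$m$ and $W$ bounded, there is a spectral sequence with
$$E_2^{a,b}=H^a(\Gamma,W\otimes\cH^b(V))$$
whose abutment in degrees $i<m$ is $H^i(\Gamma,W\otimes V)$.
\end{Main}

For the group acting on $\cX$ the spectral sequence degenerates in this range,
and we can identify the spaces $\cH^j(V)$.

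\begin{Main}\label{T2}
Let $\bG=\SL_{d+1}$, and let $k\subset K$ be any global field with completion
$K$, for example $k=\F_q(\pi)$. For $\Gamma$ of type $m$, $W$ bounded and $i<m$,
there is an isomorphism
$$H^i(\Gamma,W\otimes V)\cong\bigoplus_{a+b=i}H^a(\Gamma,W)\otimes_K
H^b(\SL_{d+1}(k),V).$$
In particular, this holds for every cocompact lattice and all $i<d$.
\end{Main}

Note that a cocompact lattice is not contained in $\SL_{d+1}(k)$ in general. Its
cohomology is nevertheless governed by that group. Over number fields, the
cohomology of the group of rational points was determined by Borel and Yang
\cite{BY} using automorphic forms.

Next, suppose that $\bG$ is split. For a dominant weight $\lambda$, let
$H^0(\lambda)$ be the induced module of highest weight $\lambda$, that is, the
space of sections of the corresponding line bundle on the flag variety. Let
$\ell(\lambda)\le r$ be the least number of roots whose $\mathbb Q$-span contains
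$\lambda$. Thus $\ell(\lambda)=r$ for all $\lambda$ outside finitely many
hyperplanes.

\begin{Main}\label{T3}
Let $\bG$ be split, $\Gamma$ of type $m$ and $W$ bounded. Then
$$H^i(\Gamma,W\otimes H^0(\lambda))=0\quad\text{for }i<\min(m,\ell(\lambda)).$$
\end{Main}

This is the substitute for the Garland--Casselman theorem. Prasad's classes
occur for $\ell(\lambda)=1$.

Finally we return to $\cX$. Let $\lambda=(\lambda_0\geq\dots\geq\lambda_d)\in
\Z^{d+1}$ and put $\bar\lambda=\frac1{d+1}\sum_j\lambda_j$. Let $\cF_\lambda$ be
the homogeneous bundle whose fibre is the induced module of
${\rm GL}_1\times{\rm GL}_d$ of highest weight $\lambda$. We use the conventions
of \cite{O}, so that $(n,0,\dots,0)$ gives $\mathcal O(n)$ and $(1,0,\dots,0,-1)$
gives the tangent bundle.

\begin{Main}\label{T4}
Let $\Gamma\subset\SL_{d+1}(K)$ be a torsion-free cocompact lattice and suppose
that $\lambda_1<\bar\lambda+1$. Then
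$$H^i(\cX_\Gamma,\cF_\lambda)\cong H^i(\Gamma,H^0(\lambda))\quad\text{for all }i.$$
If moreover $\ell(\lambda)=d$, then $\cF_\lambda^\vee\otimes\Omega^d$ has no
higher cohomology on $\cX_\Gamma$, and
$$\dim H^0(\cX_\Gamma,\cF_\lambda^\vee\otimes\Omega^d)
=(-1)^d\chi(\Gamma)\dim H^0(\lambda).$$
\end{Main}

For $d=1$, statements of this kind go back to Teitelbaum's Poisson kernel
\cite{T}.

Our results have three limitations. We do not compute $H^*(\Gamma,\F_p)$, but
reduce all algebraic coefficients to it. Non-cocompact lattices in $G$ itself,
such as $\SL_{d+1}(\F_q[\pi^{-1}])$, are not covered. And we do not determine the
coherent cohomology of $\cF_\lambda$ when the inequality of Theorem \ref{T4}
fails.

The idea behind Theorem \ref{T1} is as follows. We define $\cH^j(V)$ by cochains
which are bounded with respect to a $G$-invariant family of norms on $V$. These
groups do not change on restriction to a minimal parabolic subgroup, where $V$
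can be filtered by weights. A generic weight contributes nothing below degree
$r$. The other weights may contribute large spaces, and we do not try to
compute the cancellations among them. We only show that each contribution is
fixed by a fundamental coweight. The Weyl group symmetry of $\cH^j(V)$ then
forces $G$ to act trivially.

The use of the opposition complex for vanishing below the rank is borrowed from
Bader and Sauer \cite{BS}, who treat unitary coefficients. Controlled chain maps
are in the spirit of Bieri and Renz \cite{BR}, and Proposition \ref{generic} is
close to Schesler's work on the $\Sigma$-invariants of Borel groups \cite{Sche}.
The Grothendieck--Cousin complex, and the resolution along the boundary of $\cX$,
are used as in \cite{O}.

The paper has four parts. The first treats the representations $\cH^j(V)$. In the
second we compare them with group cohomology and prove Theorems
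\ref{T1}--\ref{T3}. The third contains the proof of Theorem \ref{T4}, and the last
gives examples.

\medskip
{\it Notation:} Algebraic groups are written in boldface and their groups of
$K$-points in ordinary type. The ring of integers of $K$ is $O_K$. Group
cohomology is always that of abstract groups. We fix a maximal split torus
$\bT\subset\bG$ and a minimal parabolic subgroup $\bP\supset\bT$ with unipotent
radical $\bN$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots occurring in
$\bN$. Choose $\omega_i\in X_*(\bT)$ with $\langle\alpha_i,\omega_i\rangle>0$ and
$\langle\alpha_j,\omega_i\rangle=0$ for $j\neq i$, and put
$t_i=\omega_i(\pi)^{-1}$. For $g\in P$, the sequence $t_i^{-n}gt_i^n$ converges as
$n\to\infty$ to an element commuting with $t_i$. The convergence is uniform on
compact sets.

\section{Controlled cohomology of algebraic representations}

\subsection{The complex $C^\bullet(G,V)$}
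Let $H\subset G$ be a closed subgroup and let $M$ be a continuous representation
of $H$ on a finite-dimensional normed $K$-vector space. We denote by $C^n(H,M)$
the space of all maps $f:H^{n+1}\to M$, not necessarily continuous, such that
$$\|f\|_\Omega:=\sup\big\{\|g_0^{-1}f(g_0,\dots,g_n)\| \ :\
g_0^{-1}g_j\in\Omega\text{ for all }j\big\}<\infty$$
for every compact $\Omega\subset H$. Such maps are called \emph{controlled}. We
regard $f$ as an additive map on $F_n(H)=\Z[H^{n+1}]$ and put $df=f\circ\partial$,
where $\partial$ is the usual alternating sum of faces. Then $C^\bullet(H,M)$ is a
complex of $H$-modules for the action
$(hf)(g_0,\dots,g_n)=hf(h^{-1}g_0,\dots,h^{-1}g_n)$. It is exact in $M$: if $s$ is
a linear section of a surjection, then $g_0s(g_0^{-1}f(g_0,\dots,g_n))$ is a
controlled lift of $f$. We define
$$\cH^j(V)=H^j(C^\bullet(G,V)).$$

For maps $a,b:H\to H$, the prism operator
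$$\Pi(a,b)(g_0,\dots,g_n)=\sum_{j=0}^n(-1)^j
\big(a(g_0),\dots,a(g_j),b(g_j),\dots,b(g_n)\big)$$
satisfies $\partial\Pi+\Pi\partial=b-a$. If the elements $g^{-1}a(g)$ stay in a
compact set, then composition with $a$ and with $\Pi({\rm id},a)$ preserves
controlled maps.

\begin{Lemma}\label{coarse}
{\rm (i)} Restriction $C^\bullet(G,V)\to C^\bullet(P,V)$ is a $P$-equivariant
quasi-isomorphism.

{\rm (ii)} Let $G_0\subset G$ be a compact open subgroup. The inclusion of the
subcomplex of maps which factor through $(G/G_0)^{\bullet+1}$ is a $G$-equivariant
quasi-isomorphism.
\end{Lemma}

\begin{proof}
As $P\backslash G$ is compact, there is a retraction $a:G\to P$ with $g^{-1}a(g)$
in a fixed compact set. Composition with $a$ is a homotopy inverse to
restriction. For (ii), let $a$ send $g$ to a chosen representative of $gG_0$.
\end{proof}

\subsection{The opposition complex}
Consider the Tits building of $G$, which has dimension $r-1$; see \cite{AB} for
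the standard facts used here. Let $c_+$ be the chamber given by $\bP$, and let
$c_-$ be the opposite chamber in the apartment of $\bT$. For $\Omega\subset P$, let
$\Delta(\Omega)$ be the subcomplex formed by the chambers $gc_-$, $g\in\Omega$, and
their faces.

\begin{Lemma}\label{opp}
For every non-empty compact $\Omega\subset P$ there is a compact
$\Omega'\subset P$ containing it such that
$\tilde H_j(\Delta(\Omega),\Z)\to\tilde H_j(\Delta(\Omega'),\Z)$ is zero for all
$j\le r-2$.
\end{Lemma}

\begin{proof}
The chambers opposite to every chamber of the apartment of $\bT$ are the
$K$-points of a non-empty open subset of the rational variety $\bG/\bP$, so such
chambers exist. Since $G$ is transitive on pairs of opposite chambers, we find an
apartment $\cA\ni c_-$ all of whose chambers are opposite to $c_+$.

Let $c$ be the chamber of $\cA$ opposite to $c_-$. Let $N_c$ be a compact open
subgroup of the unipotent radical of the stabilizer of $c$. We take it so small
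that all chambers of $\cU=\bigcup_{u\in N_c}u\cA$ are still opposite to $c_+$.
They then form a compact subset of $Nc_-\cong N$, and this subset contains the
neighborhood $N_cc_-$ of $c_-$. A suitable $t\in T$ expands this neighborhood so
that it contains $\Omega c_-$. Hence
$\Delta(\Omega)\subset t\,\cU\subset\Delta(\Omega')$ for some compact $\Omega'$.

It remains to see that $\tilde H_j(\cU,\Z)=0$ for $j\le r-2$. Let $\sigma$ be a
simplex of $\cU$ which is not a chamber. The convex hull of $c$ and $\sigma$ lies
in every apartment containing both, hence in $\cU$. It is an intersection of
half-apartments containing $c$, and at least one half-apartment occurs because
$\sigma$ lies on a wall. So it is contractible. It also grows with $\sigma$. By
the acyclic carrier theorem, the inclusion of the $(r-2)$-skeleton into $\cU$ is
chain homotopic to a constant map.
\end{proof}

For $\emptyset\neq I\subset\{1,\dots,r\}$, let $P_I$ be the centralizer in $P$ of
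the cocharacters $\omega_i$, $i\in I$. The groups $P_I$ are the stabilizers in $P$
of the faces of $c_-$. Thus the simplices of $\Delta(P)$ are the cosets
$\sigma=gP_I$. We form the double complex
$$Z_{a,n}=\bigoplus_{|I|=a+1}\ \bigoplus_{\sigma\in P/P_I}\Z[\sigma^{n+1}].$$
Its differentials are $\partial$ and the alternating sum of the maps induced by
the inclusions $gP_I\subset gP_{I\setminus\{i\}}$. Let $Z_\bullet$ be the total
complex. The inclusions $\sigma\subset P$ on the column $a=0$, and zero on the
other columns, define a $P$-equivariant chain map $e:Z_\bullet\to F_\bullet(P)$.

For $\Omega\subset P$, let $Z_\bullet(\Omega)$ and $F_\bullet(\Omega)$ be the
subcomplexes spanned by the tuples with entries in $\Omega$. The complex
$F_\bullet(\Omega\cap\sigma)$ resolves $\Z$ if $\sigma$ meets $\Omega$, and is zero
otherwise. So $H_*(Z_\bullet(\Omega))=H_*(\Delta(\Omega),\Z)$, naturally in $\Omega$.

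We call a $P$-equivariant map between terms of these complexes \emph{local} if
for each compact $\Omega$ there is a compact $\Omega'$ such that chains with
entries in $\Omega$ go to chains with entries in $\Omega'$. By the ultrametric
inequality, composition with a local map preserves controlled cochains, however
many terms the chains have.

\begin{Lemma}\label{chainmap}
For $n\le r-1$ there are local maps $\psi_n:F_n(P)\to Z_n$ and
$\eta_n:F_n(P)\to F_{n+1}(P)$ such that $\psi$ commutes with the differentials and
$\partial\eta+\eta\partial={\rm id}-e\psi$.
\end{Lemma}

\begin{proof}
Let $\psi_0(g)$ be the element $g$ of the coset $gP_{\{1\}}$. The $\Z[P]$-module
$F_n(P)$ is free on the tuples $\tau=(1,g_1,\dots,g_n)$. Choose compact open sets
$\Omega_1\subset\Omega_2\subset\cdots$ exhausting $P$. Suppose that $\psi_{n-1}$ is
defined and that $n\le r-1$. Let $j$ be minimal with $\tau\in F_n(\Omega_j)$. Then
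$\psi_{n-1}\partial\tau$ is a reduced cycle of degree at most $r-2$, with entries
in a compact set depending only on $j$. By Lemma \ref{opp} it bounds a chain with
entries in a compact set which again depends only on $j$. We take this chain as
$\psi_n(\tau)$. The maps $\eta_n$ are obtained by the same induction, using that
$F_\bullet(\Omega)$ resolves $\Z$.
\end{proof}

\subsection{Generic and singular weights}
In this section $M$ is a finite-dimensional continuous representation of $P$ on
which $T$ acts by an algebraic character $\mu$.

\begin{Proposition}\label{generic}
If $\langle\mu,\omega_i\rangle\neq0$ for all $i$, then $H^j(C^\bullet(P,M))=0$ for
$j<r$.
\end{Proposition}

\begin{proof}
Let $C_I^\bullet$ be the complex of controlled maps on those tuples which lie in a
single coset $gP_I$. Its terms are complete for the seminorms $\|\ \|_\Omega$ with
$\Omega\subset P_I$ compact. Pick $i\in I$ and $z=t_i^{\pm1}$ with $|\mu(z)|<1$, and
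let $R_z$ be right translation by $z$. As $z$ is central in $P_I$, we have
$$\|f\circ R_z\|_\Omega=|\mu(z)|\cdot\|f\|_\Omega\qquad(f\in C_I^n).$$
Therefore $f\mapsto f-f\circ R_z$ is an automorphism of $C_I^\bullet$. It is
homotopic to zero by means of $\Pi({\rm id},R_z)$, so $C_I^\bullet$ is acyclic. The
complex of controlled cochains on $Z_\bullet$ has finitely many columns, each a sum
of complexes $C_I^\bullet$. So it is acyclic too.

Now let $f\in C^j(P,M)$ be a cocycle with $j\le r-1$. Then $f\circ e=dh$ for a
controlled cochain $h$ on $Z_{j-1}$. By Lemma \ref{chainmap} we get
$f=d(h\circ\psi_{j-1}+f\circ\eta_{j-1})$.
\end{proof}

\begin{Proposition}\label{singular}
If $\langle\mu,\omega_i\rangle=0$, then $t=t_i$ acts trivially on
$H^j(C^\bullet(P,M))$ for all $j$.
\end{Proposition}

\begin{proof}
Fix a non-principal ultrafilter on $\mathbb N$. Every bounded sequence in $M$ has a
limit along it, since $K$ is locally compact. Let $f$ be a controlled cocycle and
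put
$$f_n=f\circ R_t^n,\qquad h_n=\sum_{l=0}^{n-1}f_l\circ\Pi({\rm id},R_t).$$
Then $dh_n=f_n-f$. For compact $\Omega$, the union $\bigcup_{n\geq0}t^{-n}\Omega t^n$
is relatively compact. As $t$ acts trivially on $M$, it follows that
$\|f_n\|_\Omega$ is bounded independently of $n$. By the ultrametric inequality the
same holds for $\|h_n\|_\Omega$. So the pointwise limits $f_\infty$ and $h_\infty$
are controlled, and $dh_\infty=f_\infty-f$.

Put $a_n(g)=gt^n$, $b_n(g)=t^{-1}gt^n$ and $h'_n=f\circ\Pi(a_n,b_n)$. Then
$dh'_n=tf_n-f_n$. For each fixed $g\in P$ we have
$$a_n(g)^{-1}b_n(g)=(t^{-n}gt^n)^{-1}\,t^{-1}\,(t^{-n}gt^n)\longrightarrow t^{-1}.$$
Consider a tuple $\tau=(g_0,\dots,g_{j-1})$ with all $g_0^{-1}g_l\in\Omega$. For
large $n$, all entries of $\Pi(a_n,b_n)\tau$ lie in $g_0t^n\Omega'$, where the
compact set $\Omega'$ depends on $\Omega$ but not on $\tau$. Thus
$\limsup_n\|g_0^{-1}h'_n(\tau)\|$ is bounded in terms of $f$ and $\Omega$ alone.
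Hence the pointwise limit $h'_\infty$ exists and is controlled, and
$dh'_\infty=tf_\infty-f_\infty$.
\end{proof}

\subsection{The $G$-representation $\cH^j(V)$}

\begin{Theorem}\label{trivial}
Let $j<r$. Then $G$ acts trivially on $\cH^j(V)$. If no $\bT$-weight of $V$ lies in
the span of $r-1$ roots, then $\cH^j(V)=0$.
\end{Theorem}

\begin{proof}
The representation $V$ has a $P$-stable filtration whose graded pieces are its
$\bT$-weight spaces. The second assertion follows from Lemma \ref{coarse} and
Proposition \ref{generic}. In general, Propositions \ref{generic} and
\ref{singular} and the long exact sequences show that
\begin{equation}\label{ann}
\prod_{i=1}^r(t_i-1)^{\dim V}\quad\text{annihilates }\cH^j(V).
\end{equation}
Let $\Lambda=\{\omega(\pi):\omega\in X_*(\bT)\}\cong\Z^r$, and let
$J\subset K[\Lambda]$ be the annihilator of $\cH^j(V)$. Because all of $G$ acts on
$\cH^j(V)$, the ideal $J$ is stable under the Weyl group.

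Let $\chi:\Lambda\to\overline K^\times$ be a zero of $J$. We claim that $\chi$ has
finite order. Otherwise, composing $\chi$ with a non-zero homomorphism
$\chi(\Lambda)\to\Z$ gives a non-zero $\xi\in X^*(\bT)$. After conjugating $\chi$ by
the Weyl group, we may assume that $\xi$ is dominant. The relative root system is
irreducible, so $\langle\xi,\omega_i\rangle>0$ for all $i$. Then $\chi(t_i)\neq1$
for all $i$, in contradiction to \eqref{ann}.

On a subvariety of positive dimension in a torus over $\overline K$, some
coordinate takes all but finitely many values. Such a subvariety therefore has
points of infinite order. So $J$ has only finitely many zeros, all of finite
order. Hence $t_1^n-1$ is nilpotent modulo $J$ for some $n\geq1$. In characteristic
$p$ this implies $t_1^{np^s}-1\in J$ for large $s$. The kernel of the action of $G$
on $\cH^j(V)$ is thus a non-central normal subgroup. The only such subgroup is $G$
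\cite[Ch.~I, 1.5.6 and 2.3.1]{Ma}.
\end{proof}

\section{The cohomology of $\Gamma$}

\subsection{The fundamental spectral sequence}
If a group has property $FP_m$, then its cohomology commutes with filtered
inductive limits of coefficients in degrees $<m$. A group $\Gamma$ of type $m$ has
this property. Indeed, it acts on the Bruhat--Tits building with finitely many
orbits of cells and with stabilizers having property $FP_m$, so that
\cite[Prop.~1.1]{Br} applies.

\begin{Example}\label{examples}
(a) A cocompact lattice in $G$ is of type $r$.

(b) Let $k$ be a global field, $v$ a place with $k_v=K$, and $\bH$ a $k$-group with
$\bH_K=\bG$. Let $S\ni v$ be a finite set of places and let $\Gamma\subset\bH(k)$
be $S$-arithmetic. Then $\Gamma\cap G_0$ is $(S\setminus\{v\})$-arithmetic. If
$\bH$ is $k$-anisotropic, both groups are cocompact lattices in the corresponding
products, and $\Gamma$ is of type $r$. If $\bH$ is isotropic, put
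$s=\sum_{w\in S\setminus\{v\}}{\rm rk}_{k_w}\bH$ and suppose that $s\ge2$. Then
$\Gamma$ is dense in $G$ by strong approximation, and $\Gamma\cap G_0$ has property
$FP_{s-1}$ by the rank theorem \cite{BKW}. So $\Gamma$ is of type $\min(r,s-1)$.

(c) Let $\bG$ be split, with its Chevalley model. Let $k=\F_q(\pi)$, and let $S$ be
a set of at least $r+2$ places containing $0$ and $\infty$. Then
$\Gamma=\bP(O_S)$ is of type $r$. Indeed, $\Gamma$ contains $\Lambda$ and a dense
subgroup of $N$, so it is transitive on $G/\bG(O_K)$ by the Iwasawa decomposition.
Further, $\bP(O_{S'})$ has property $FP_{|S'|-1}$ for every non-empty finite set
of places $S'$ \cite[Theorem A]{Bu}. We apply this to $S'=S\setminus\{0\}$.
\end{Example}

\begin{Proposition}\label{compare}
Let $\Gamma$ be of type $m$ and let $W$ be bounded. For $i<m$ there is an
isomorphism, natural in $\Gamma$,
$$\mathbb H^i(\Gamma,W\otimes C^\bullet(G,V))\cong H^i(\Gamma,W\otimes V).$$
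\end{Proposition}

\begin{proof}
Put $M=W\otimes V$. Let $A^n$ be the space of all maps $(G/G_0)^{n+1}\to M$. Then
$A^\bullet$ is a resolution of $M$. By Lemma \ref{coarse} we may replace
$W\otimes C^\bullet(G,V)$ by its intersection $C^\bullet$ with $A^\bullet$. It suffices
to prove that $H^a(\Gamma,A^n/C^n)=0$ for all $n$ and all $a<m$.

Let $\sigma$ run through representatives of the $\Gamma$-orbits in
$(G/G_0)^{n+1}$. The maps $f\mapsto(\gamma\mapsto\gamma f(\gamma^{-1}\sigma))$
identify $A^n$ with $\prod_\sigma{\rm Coind}_{\Gamma_\sigma}^\Gamma M$. For compact
$\Omega$, the tuples with all $g_0^{-1}g_j\in\Omega$ form finitely many orbits.
Since $W$ is bounded, $C^n$ consists therefore of those elements whose components
are bounded functions $\Gamma\to M$, with no uniformity in $\sigma$. The stabilizer
$\Gamma_\sigma$ is the preimage of a compact open subgroup. So it has property
$FP_m$ and preserves an $O_K$-lattice $L_\sigma\subset M$. We get
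$$A^n/C^n=\prod_\sigma\varinjlim_l\,
{\rm Coind}_{\Gamma_\sigma}^\Gamma(M/\pi^{-l}L_\sigma).$$
For $a<m$, the finiteness properties of $\Gamma$ and $\Gamma_\sigma$ together with
Shapiro's lemma give
$$H^a(\Gamma,A^n/C^n)=\prod_\sigma\varinjlim_lH^a(\Gamma_\sigma,M/\pi^{-l}L_\sigma)
=\prod_\sigma H^a\big(\Gamma_\sigma,\varinjlim_lM/\pi^{-l}L_\sigma\big)=0.\qedhere$$
\end{proof}

Theorem \ref{T1} follows from Theorem \ref{trivial}, Proposition \ref{compare} and
the hypercohomology spectral sequence.

\begin{Corollary}\label{first}
{\rm (i)} Let $\Gamma$ be of type $m$ and let $j<m$. If $\cH^b(V)=0$ for all $b<j$,
then $H^j(\Gamma,W\otimes V)=W^\Gamma\otimes\cH^j(V)$.

{\rm (ii)} If $\bG$ is split, then $\cH^j(V)$ is finite-dimensional for $j<r$.
\end{Corollary}

\begin{proof}
Part (i) is read off from the spectral sequence. For (ii), take $W=K$ and $\Gamma$
as in Example \ref{examples}(c), and use induction on $j$. The differentials
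leaving $E_2^{0,j}=\cH^j(V)$ land in subquotients of
$H^a(\Gamma,\cH^{j+1-a}(V))$ with $2\le a\le j+1$. Their common kernel is a quotient
of $H^j(\Gamma,V)$. All these spaces are finite-dimensional by property $FP_r$.
\end{proof}

\subsection{Evaluation of the spectral sequence for $\SL_{d+1}$}
Here $\bG=\SL_{d+1}$ and $r=d$.

\begin{Lemma}\label{Ktheory}
Let $F$ be a local or global field of characteristic $p$. Then
$H_a(\SL_{d+1}(F),\F_p)=0$ for $0<a\le d$.
\end{Lemma}

\begin{proof}
For an infinite field one has $H_a(\SL_n(F),\SL_{n-1}(F);\Z)=0$ for $a<n$
\cite{Schl}. So we may replace $\SL_{d+1}(F)$ by the stable group $\SL(F)$. The
space $B\SL(F)^+$ is simply connected, with homotopy groups $K_n(F)$ for $n\geq2$.
By \cite{GL} these groups have no $p$-torsion, and $K_n(F)/p=K_n^M(F)/p$. The latter
embeds into $\Omega^n_F$ \cite[Theorem 2.1]{BK}, which vanishes for $n\ge2$ because
$[F:F^p]=p$. Thus all homotopy groups are uniquely $p$-divisible, and the reduced
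$\F_p$-homology is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Consider the hypercohomology spectral sequence of $C^\bullet(G,V)$ for the abstract
group $G$. By Theorem \ref{trivial} and Lemma \ref{Ktheory}, we have
$E_2^{0,b}=\cH^b(V)$ and $E_2^{a,b}=0$ for $b<d$ and $0<a\le d$. Hence
$\mathbb H^b(G,C^\bullet(G,V))\to\cH^b(V)$ is bijective for $b<d$. The inverse maps
define a morphism
$$\bigoplus_{b<d}\cH^b(V)[-b]\longrightarrow C^\bullet(G,V)$$
in the derived category of $K[G]$-modules, whose cone has no cohomology in degrees
$<d$. We tensor with $W$ and apply Proposition \ref{compare} and Corollary
\ref{first}(ii). This gives isomorphisms, natural in $\Gamma$,
\begin{equation}\label{Kuenneth}
\bigoplus_{a+b=i}H^a(\Gamma,W)\otimes\cH^b(V)\cong H^i(\Gamma,W\otimes V),
\qquad i<m.
\end{equation}
The group $\SL_{d+1}(k)$ is the directed union of the groups $\SL_{d+1}(O_S)$ with
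$v\in S$ and $|S|\geq3$. They are of type $d$ by Example \ref{examples}(b).
Cohomology with finite-dimensional coefficients is dual to homology, so it turns
directed unions into projective limits. Thus \eqref{Kuenneth} holds for
$\Gamma=\SL_{d+1}(k)$, $W=K$ and $i<d$. By Lemma \ref{Ktheory} it then reads
$\cH^i(V)\cong H^i(\SL_{d+1}(k),V)$.
\end{proof}

\subsection{Induced modules}
Now let $\bG$ be split, and let $A=O_S$ be as in Example \ref{examples}(c). By
Corollary \ref{first}, the vanishing of $\cH^j(V)$ can be tested on the soluble
group $\bP(A)=\bT(A)\ltimes\bN(A)$. We do this by removing one root at a time.

Let $\bU$ be a quotient of $\bN$ by a normal subgroup which is a product of root
groups. Let $\bU'\subset\bU$ be a subgroup which is a product of root groups. Then
$R=K[\bU/\bU']$ is a polynomial ring. For a $K[\bT(A)]$-module $Q$ of arbitrary
dimension, we put
$$h^j(R\otimes Q)=\varinjlim_{R_0}H^j(\bT(A)\ltimes\bU(A),R_0\otimes Q),$$
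where $R_0$ runs through the finite-dimensional $\bT\ltimes\bU$-submodules of $R$.
In other words, $h^*$ is computed by cochains whose values have bounded degree.

Let $\Theta$ be a set of roots and let $\nu\in X^*(\bT)$. We call $Q$ a
\emph{$(\Theta,\nu)$-module} if $\omega(\pi)$ acts on it by
$\pi^{\langle\nu,\omega\rangle}$ for every $\omega\in X_*(\bT)$ orthogonal to
$\Theta$.

\begin{Lemma}\label{roots}
Suppose that $\Theta$ contains the roots of $\bU'$ and that $Q$ is a
$(\Theta,\nu)$-module. Then $h^j(R\otimes Q)=0$ whenever $j+|\Theta|<\ell(\nu)$.
\end{Lemma}

\begin{proof}
We use induction on $\dim\bU$. Let $\bU=1$. As $\nu$ is not in the span of
$\Theta$, some $\omega(\pi)\in\bT(A)$ acts on $Q$ by a scalar different from $1$. A
central element acts trivially on cohomology, so the cohomology vanishes.

If $\bU\neq1$, let $\alpha$ be a root of $\bU$ of maximal height. The root group
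$\bU_\alpha$ is central in $\bU$. We apply the Hochschild--Serre spectral sequence
for $\bU_\alpha(A)$.

Case 1: $\bU_\alpha\subset\bU'$. Then $\bU_\alpha$ acts trivially on $R$, and
$\alpha\in\Theta$. The $E_2$-terms are the groups
$h^a(R\otimes H^b(\bU_\alpha(A),Q))$, formed for $\bU/\bU_\alpha$. Each
$H^b(\bU_\alpha(A),Q)$ is a $(\Theta,\nu)$-module, so these terms vanish for
$a\le j$.

Case 2: $\bU_\alpha\not\subset\bU'$. Then $R=R'[x]$ with
$R'=K[\bU/\bU_\alpha\bU']$, where $x$ has weight $-\alpha$ and $\bU_\alpha$ acts by
translating $x$. An element $u\in\bU(A)$ sends $x$ to $x+c_u$ with $c_u\in R'$. By
passing to the limit, it suffices to treat the submodule
$R'\otimes K[x]_{\le n}\otimes Q$ for fixed $n$. Put
$$Q^b=H^b(\bU_\alpha(A),K[x]_{\le n}\otimes Q).$$
The finite-dimensional submodules $R_0$ of $R'\otimes K[x]_{\le n}$ and the
$\bU_\alpha$-modules $R'_0\otimes K[x]_{\le n}$, with $\dim R_0'<\infty$, are mutually
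cofinal. So the inductive system $H^b(\bU_\alpha(A),R_0\otimes Q)$ is equivalent to
the system of submodules of bounded degree in $R'\otimes Q^b$. Hence the
$E_2$-terms are the groups $h^a(R'\otimes Q^b)$, again defined by cochains of
bounded degree.

Since $A$ is infinite, $Q^0=Q$. So the row $b=0$ vanishes for $a\le j$ by
induction. Let $b\geq1$. We filter $Q^b$ by the images of the groups
$H^b(\bU_\alpha(A),K[x]_{\le l}\otimes Q)$ for $l\le n$. If $D^{(s)}$ denote the Hasse
derivatives, then
$$u(f\otimes g)=\sum_{s\geq0}u(f)\,c_u^s\otimes D^{(s)}g\qquad(f\in R',\ g\in K[x]).$$
The $D^{(s)}$ commute with translations, and they lower the degree if $s\geq1$.
Therefore $\bU(A)$ acts on each graded piece $R'\otimes{\rm gr}_lQ^b$ through the
first factor only. If $\omega$ is orthogonal to $\alpha$, then $\omega(\pi)$
centralizes $\bU_\alpha(A)$ and fixes $x$. Thus ${\rm gr}_lQ^b$ is a
$(\Theta\cup\{\alpha\},\nu)$-module. By induction, the rows $b\geq1$ vanish for
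$a\le j-1$. So all terms with $a+b=j$ are zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Write $V=H^0(\lambda)=H^0(\bG/\bP,\cL)$. The higher cohomology of $\cL$ vanishes by
Kempf's theorem \cite[II.4.5]{Ja}. So the Grothendieck--Cousin complex \cite{Ke} is
a resolution of $V$ by algebraic $\bP$-modules. Its term in degree $c$ is the sum
of the modules $H^c_X(\bG/\bP,\cL)$ over the Schubert cells $X$ of codimension $c$.

Fix such a cell. We have $X=\bN/\bN'$, where $\bN'$ is the stabilizer of the
$\bT$-fixed point of $X$. It is the product of the root groups for a set $\Theta$
of $c$ positive roots. At the fixed point, the normal bundle $\cN$ of $X$ has the
weights $-\alpha$, $\alpha\in\Theta$, and $\cL$ has a weight $\nu$ which is conjugate
to $\lambda$. As $X$ is affine, $H^c_X(\bG/\bP,\cL)$ has an exhaustive increasing
$\bP$-stable filtration with graded pieces
\begin{equation}\label{localcoh}
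H^0\big(X,({\rm Sym}^n\cN^\vee)^\vee\otimes\det\cN\otimes\cL\big),\qquad n\geq0.
\end{equation}
By filtering the fibres, we refine it to a filtration with graded pieces
$K[\bN/\bN']\otimes\nu'$, where $\nu'\in\nu+\Z\Theta$. Each such character $\nu'$ is
a $(\Theta,\nu)$-module.

The group $\bP(A)$ has property $FP_r$, so $H^j(\bP(A),-)$ commutes with filtered
inductive limits for $j<r$. Hence Lemma \ref{roots} gives
$H^j(\bP(A),H^c_X(\bG/\bP,\cL))=0$ for $j+c<\ell(\nu)=\ell(\lambda)$. It follows that
$H^i(\bP(A),V)=0$ for $i<\ell(\lambda)$. By Corollary \ref{first}(i) and induction,
$\cH^i(V)=0$ for $i<\ell(\lambda)$. Now we apply Theorem \ref{T1} to $\Gamma$.
\end{proof}

\section{Compact quotients of Drinfeld's upper half space}

In this part $G=\SL_{d+1}(K)$ and $G_0=\SL_{d+1}(O_K)$. We write $G_n$ for the
principal congruence subgroup of level $\pi^n$. As in \cite{O}, the action on
$\P^d_K$ is $g\cdot[x]=[xg^{-1}]$, and standard parabolic subgroups are lower
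triangular. Let $\Gamma$ and $\cF=\cF_\lambda$ be as in Theorem \ref{T4}. By
transitivity of induction and Kempf's theorem, $V=H^0(\P^d_K,\cF)$ equals
$H^0(\lambda)$, and $H^i(\P^d_K,\cF)=0$ for $i>0$.

\subsection{Local cohomology along the boundary}
Let $Q\subsetneq G$ be a standard parabolic subgroup. Let
$Y=V(X_{d+1-i},\dots,X_d)$ be the smallest linear subspace in the flag defining
$Q$, and let $o\in G/Q$ be the base point. For a compact open $D\subset G/Q$, put
$Y_D=\bigcup_{go\in D}gY$. Set
$$\cM_Q=\varprojlim\ \bigoplus_DH^i_{Y_D}(\P^d_K,\cF),$$
where the limit is over the finite partitions of $G/Q$ into compact open sets $D$,
and the local cohomology is analytic. This is a $G$-module, with a compatible
action of the characteristic functions $1_D$.

For $n\geq2$, put $D_n=G_no$. Let $Y_n$ be the tube around $Y$ defined by
$|x_j|<|\pi|^{n-1}\max_l|x_l|$ for all $j>d-i$, and put
$B_n=H^i_{Y_n}(\P^d_K,\cF)$. Since $Y_{D_n}\subset Y_n$, the component at $D_n$ gives
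a $G_n$-equivariant map
$$p_n:\cM_Q\to B_n,\qquad\text{with}\quad p_n(\mu)=p_n(1_{D_n}\mu).$$

We use the following results of Orlik \cite[Lemma 1.3.1, Propositions 2.2.1 and
2.2.4]{O}. In characteristic $p$ they are due to Linden \cite[\S\S2, 3]{Li}, who
also corrects the proof of the first one.

\begin{enumerate}
\item[(A)] The space $B_n$ is a Banach space for the topology coming from the
\v Cech complex of the covering of $\P^d_K\setminus Y_n$ by the affinoids
$\{|x_j|\geq|\pi|^{n-1}\max_l|x_l|\}$, $j>d-i$. The algebraic local cohomology
$H^i_Y(\P^d_K,\cF)$ is dense in it.
\item[(B)] The maps $\mu\mapsto gp_n(g^{-1}\mu)$ identify $\cM_Q$ with
$\varprojlim_n\bigoplus_gH^i_{gY_n}(\P^d_K,\cF)$, where $g$ runs through
$G_0/G_n(Q\cap G_0)$. This makes $\cM_Q$ a Fr\'echet space on which the elements of
$G$ and the functions $1_D$ act continuously.
\item[(C)] The $G$-module $\cF(\cX)/V$ has a finite filtration, each of whose graded
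pieces has a finite right resolution by finite direct sums of modules $\cM_Q$.
\end{enumerate}

The resolutions in (C) are the rows of the spectral sequence of \cite[\S2.2]{O}.
They have cohomology only at the left end because $H^i(\P^d_K,\cF)=0$ for $i>0$.

Let $\omega$ be the cocharacter with entries $-i$ in the first $d+1-i$ places and
$d+1-i$ in the last $i$ places, and put $z=\omega(\pi)^{-1}$. For $q\in Q$, each
entry of $z^{-1}qz$ is an integral multiple of the corresponding entry of $q$.
Further, $zD_n\subset D_n$ and $zY_n\subset Y_n$. Hence $z$ induces an endomorphism
$z_*$ of $B_n$, and
\begin{equation}\label{pz}
p_n(z^l\,1_{D_n}\mu)=z_*^l\,p_n(\mu)\qquad(l\geq0).
\end{equation}

\begin{Lemma}\label{contract}
The group $G_n$ acts on $B_n$ by uniformly bounded operators, and $\|z_*^l\|\to0$
as $l\to\infty$.
\end{Lemma}

\begin{proof}
The group $G_n$ preserves each of the affinoids in (A). It also preserves the
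supremum norms defined by the model of $\cF$ over $O_K$. This gives the first claim.

By Laurent expansion, the terms of the \v Cech complex are completed orthogonal
sums of their $\omega$-weight spaces, for equivalent norms. The differentials
respect the weights. By the density in (A), only the weights of $H^i_Y(\P^d_K,\cF)$
occur in $B_n$. As $z$ acts in weight $w$ by $\pi^{-w}$, it suffices to show that
these weights are negative.

The space $H^i_Y(\P^d_K,\cF)$ consists of the global sections of a sheaf which is
filtered by the bundles $({\rm Sym}^l\cN^\vee)^\vee\otimes\det\cN\otimes\cF|_Y$,
$l\geq0$, where $\cN$ is the normal bundle of $Y$; compare \eqref{localcoh}. The
cocharacter $\omega$ fixes $Y$ pointwise. It has weight $-(d+1)$ on $\cN$, which has
rank $i$. Its weights on $\cF|_Y$ are at most $i(d+1)(\lambda_1-\bar\lambda)$, as
one sees in the fibre at $[1:0:\dots:0]$. So all weights are at most
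$i(d+1)(\lambda_1-\bar\lambda-1)<0$.
\end{proof}

\subsection{Acyclicity of the boundary terms}

\begin{Proposition}\label{acyclic}
We have $H^j(\Gamma,\cM_Q)=0$ for all $j$.
\end{Proposition}

\begin{proof}
The group $\Gamma$ acts freely on $\cS=G/G_0$. So $H^*(\Gamma,\cM_Q)$ is computed by
the $\Gamma$-equivariant maps $f:\cS^{j+1}\to\cM_Q$.

By the Iwasawa decomposition, a pair $(x,y)\in\cS\times G/Q$ has the form
$(gG_0,go)$, with $g$ unique up to $Q\cap G_0$. Since
$z^{-1}(Q\cap G_0)z\subset G_0$, we may define $\phi_y(x)=gzG_0$. This is
$G$-equivariant in $(x,y)$ and locally constant in $y$, and $\phi_y^l(x)=gz^lG_0$.
For a tuple $\sigma$, put
$$(\Phi f)(\sigma)=\sum_D1_D\,f(\phi_D\sigma).$$
Here $D$ runs through a partition of $G/Q$ on whose members $\phi_y\sigma$ takes a
constant value $\phi_D\sigma$. Then $\Phi$ is an endomorphism of our complex, and
$\Phi^l$ is given by the same formula with $\phi_y^l$. Replacing $\phi_y$ by
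$\Pi({\rm id},\phi_y)$ gives a homotopy between $\Phi$ and the identity.

We claim that $(\Phi^lf)(\sigma)\to0$ for all $f$ and $\sigma$. Granting this,
$\sum_l\Phi^l$ is an inverse of the null-homotopic map $1-\Phi$, and the proposition
follows.

Choose $s$ so that the entries of $\sigma$ lie in the finite $G_0$-stable set
$$\cS'=\{gG_0:\pi^sg\text{ has integral entries}\}.$$
Let $n$ be so large that $G_n$ fixes $\cS'$ pointwise, and let $g\in G_0$. By (B)
it is enough to show that $p_n(g^{-1}(\Phi^lf)(\sigma))\to0$.

Put $J_l=G_n\cap z^lG_nz^{-l}$. This group contains $G_n\cap Q$, and $J_lo=z^lD_n$
by the Iwahori decomposition of $G_n$. So $gD_n$ is the disjoint union of the sets
$guz^lD_n$, where $u$ runs through representatives of $G_n/J_l$. Write an entry of
$\sigma$ as $guqG_0$ with $q\in Q$. The map $\phi^l_{guo}$ sends it to
$guz^l\cdot(z^{-l}qz^l)G_0$. Therefore
$$\phi^l_{guo}\,\sigma=guz^l\tau_u\qquad\text{with }\tau_u\in(\cS')^{j+1}.$$
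The group $guJ_l(gu)^{-1}$ fixes both $\sigma$ and $guz^l\tau_u$. By equivariance,
$\phi^l_y\sigma=guz^l\tau_u$ for all $y\in guz^lD_n$. Using \eqref{pz}, we obtain
$$p_n\big(g^{-1}(\Phi^lf)(\sigma)\big)=\sum_uu\,z_*^l\,p_n(\mu_u),\qquad
\mu_u=(guz^l)^{-1}f(guz^l\tau_u).$$
As $f$ is $\Gamma$-equivariant and $\Gamma\backslash\cS$ is finite, the elements
$h^{-1}f(h\tau)$ with $h\in G$ and $\tau\in(\cS')^{j+1}$ lie in finitely many
$G_n$-orbits. By Lemma \ref{contract}, the vectors $p_n(\mu_u)$ are thus bounded
independently of $l$ and $u$. The same lemma and the ultrametric inequality show
that the sum tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Since $\cX$ is a Stein space, $H^i(\cX_\Gamma,\cF)=H^i(\Gamma,\cF(\cX))$. By (C) and
Proposition \ref{acyclic}, the module $\cF(\cX)/V$ has no $\Gamma$-cohomology. This
proves the first assertion. The quotient of the Bruhat--Tits building by $\Gamma$ is
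a finite classifying complex of dimension $d$. If $\ell(\lambda)=d$, Theorem
\ref{T3} shows that $H^*(\Gamma,V)$ is concentrated in degree $d$. So it has
dimension $(-1)^d\chi(\Gamma)\dim V$. We conclude by Serre duality.
\end{proof}

\section{Examples}
Let $\Gamma\subset\SL_{d+1}(K)$ be a torsion-free cocompact lattice. For this group,
$\ell(\lambda)=d$ if and only if no non-empty proper subfamily of
$(\lambda_0,\dots,\lambda_d)$ has the mean value $\bar\lambda$.

\subsection{Representations of degree prime to $d+1$}
Let $V$ be any algebraic representation of ${\rm GL}_{d+1}$ on which the scalars act
by their $n$-th power, with $n$ prime to $d+1$. It may be simple, or a tensor
product of Frobenius twists, for instance. No weight of $V$ lies in the span of
$d-1$ roots. By Theorems \ref{trivial} and \ref{T1}, $H^i(\Gamma,V)=0$ for
$i\neq d$. The dimension of $H^d(\Gamma,V)$ is then proportional to the covolume of
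$\Gamma$. So the range $i<d$ in Theorem \ref{T2} cannot be enlarged.

\subsection{$\cF=\mathcal O(n)$}
Let $\lambda=(n,0,\dots,0)$ with $n>0$. Then $\ell(\lambda)=d$, and the inequality of
Theorem \ref{T4} holds. Hence $H^i(\Gamma,{\rm Sym}^nK^{d+1})=0$ for $i<d$ and for
every $p$. The space $H^0(\cX_\Gamma,\Omega^d(-n))$ of modular forms of weight
$n+d+1$ has dimension $(-1)^d\chi(\Gamma)\binom{n+d}{d}$.

\subsection{The tangent bundle}
Let $d\geq2$ and $\lambda=(1,0,\dots,0,-1)$. Then $H^0(\lambda)=\mathfrak{pgl}_{d+1}$
and $\ell(\lambda)=1$. The map $g\mapsto\frac{dg}{d\pi}g^{-1}$ is a cocycle on
$\SL_{d+1}(\F_q(\pi))$. Its value at $g={\rm diag}(\pi,\pi^{-1},1,\dots,1)$ is a
non-scalar diagonal matrix, whereas a coboundary has zero diagonal at this element.
So its class is non-zero. By Theorems \ref{T2} and \ref{T4} we get
$$H^1(\cX_\Gamma,T_{\cX_\Gamma})\cong H^1(\Gamma,\mathfrak{pgl}_{d+1})\cong
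H^1(\SL_{d+1}(\F_q(\pi)),\mathfrak{pgl}_{d+1})\neq0.$$
This is the non-vanishing observed in \cite{Pr}. It shows that $\ell(\lambda)$ cannot
be replaced by $r$ in Theorem \ref{T3}.

\end{document}
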